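\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem*{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\T{\mathbb{T}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\cA{\mathscr{A}}
\def\cG{\mathscr{G}}
\def\cF{\mathscr{F}}
\def\cU{\mathscr{U}}
\def\cN{\mathscr{N}}
\def\cO{\mathscr{O}}

\begin{document}

\title[Universal scaling laws for bundle collapse]{THE BREAKDOWN OF HYPERBOLICITY OVER INVARIANT CIRCLES BY BUNDLE COLLAPSE:\\ A PROOF OF THE UNIVERSAL SCALING LAWS FOR TYPICAL ANALYTIC COCYCLES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the linearized dynamics over an invariant circle with a Diophantine rotation loses hyperbolicity when two invariant bundles collide while the Lyapunov exponents stay apart. Haro and de la Llave found numerically that this transition follows power laws, and proposed that their exponents are universal.

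We prove this for typical one-parameter families of analytic cocycles in any dimension. At distance $\tau$ from the critical parameter, the minimal angle between the bundles is $\alpha\tau+o(\tau)$. The sum of the exponents of the dominating bundle exceeds its critical value by $\beta\tau^{1/2}+O(\tau^{3/4})$. The collision is a quadratic tangency along a single orbit, and it takes place on a hypersurface in the space of cocycles.

``Typical'' is meant both in the sense of measure and in the sense of category. No large coupling, monotonicity or special shape of the cocycle is assumed. For a typical analytic potential, the same laws hold at every gap edge of the Schr\"odinger operator where the Lyapunov exponent is positive.

The proof combines an a-posteriori theorem with a continuation argument which shows that its hypotheses are almost surely met.
\end{abstract}

\maketitle

\noindent\textbf{keywords:} invariant circles, bundle collapse, quasi-periodic cocycles, scaling laws, prevalence.

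\section{Introduction}\label{introduction}

Normal hyperbolicity is the property that makes an invariant circle persist under perturbations \cite{Fen72,Man78}. To know where the regular behavior of a forced oscillator ends, one has to know how hyperbolicity is lost.

One possibility is that two rates of growth approach each other. When the motion on the circle is quasi-periodic there is a second one, called \emph{bundle collapse}. The rates stay apart, but the angle between the corresponding invariant bundles goes to zero at some places.

Haro and de la Llave \cite{HdlL06,HdlL07} explored this scenario numerically. They found that the minimal angle and the Lyapunov multipliers follow power laws in the parameter, with exponents that appear to be universal. For the linearization around the invariant circle of the rotating H\'enon map, the exponents are close to $1$ and $1/2$. Yao and de la Llave \cite{YdlL21} give an algorithm designed to continue invariant circles up to their breakdown, and they point to these scaling relations as a problem for mathematical analysis.

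In this paper we prove that \emph{in a typical family of analytic cocycles over a Diophantine rotation, every bundle collapse has the exponents $1$ and $1/2$} (Theorem~\ref{main}). The dimensions of the cocycle and of the bundles are arbitrary. We also obtain the limiting shape of the angle near the collision.

\begin{remark}\label{scope}
We need the cocycle to remain analytic at the critical parameter. This covers the collapse of bundles over a circle that survives, as in the rotating H\'enon map. It also covers the destruction of invariant circles of quasi-periodically forced M\"obius maps (Section~\ref{circles}).

It does not cover breakdowns in which the circle carrying the cocycle itself loses regularity, as in the dissipative standard map \cite{CF12}. We do not treat several frequencies.
\end{remark}

\subsection{Description of the Method}

We work with \emph{critical sets}: sets of phases such that the cocycle grows properly along every orbit segment that avoids them. If a critical set has long return times, the invariant bundles have accurate finite-time approximations on it. The proof has three parts.

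\begin{itemize}
\item[a)] Suppose that the finite-time angle is small only near one non-degenerate minimum. Then the critical set can be shrunk to a single interval. By the Diophantine condition this interval has a much longer return time, so the procedure can be repeated forever, with no exclusion of parameters. This gives an a-posteriori theorem which contains the scaling laws.

\item[b)] Every analytic cocycle with a gap in its Lyapunov spectrum has a critical set whose return time is an arbitrarily high power of the logarithm of its condition numbers. This separation of scales takes the place of a large coupling constant. It leaves enough room to apply transversality to the finite-time angle with analytic perturbations.

\item[c)] Transversality does not remove simple zeros of the finite-time angle. Such zeros are compatible with hyperbolicity if they resonate at a later scale. We deal with them by following the family from the hyperbolic side, and showing that the first zero to appear is of the type required in a).
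\end{itemize}

\subsection{Some Remarks on Comparison with Other Results}

The earlier proofs of such laws at a collapse that we know of concern Schr\"odinger cocycles whose critical points are prescribed by the hypotheses.

\begin{itemize}
\item Bjerkl\"ov and Saprykina \cite{BS08} proved the linear law for the angle in a particular model. Ohlson Timoudas \cite{Tim18} proved it at the bottom of the spectrum, for large coupling and a $C^2$ potential with a unique non-degenerate minimum.

\item In the latter setting, Figueras and Ohlson Timoudas \cite{FT18} proved that the Lyapunov exponent is exactly $\frac12$-H\"older. Xu, Ge and Wang \cite{XGW20} did so at all gap edges for large potentials of cosine type. These results allow finitely differentiable potentials, which ours do not.

\item Square root singularities at gap edges of the almost Mathieu operator were obtained by Puig \cite{Pui06}. Ge and Jitomirskaya \cite{GJ24} proved $\frac12$-H\"older continuity of the integrated density of states for non-critical operators of acceleration one.

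\item Ye and You \cite{YY26} show that every H\"older exponent $1/(2n)$ is attained by the integrated density of states at some spectral edge with positive Lyapunov exponent. So one cannot expect a universal exponent without discarding some families.

\item Liang, Wang and Xu \cite{LWX26} analyze the zeros of finite-time angles for prevalent small perturbations of the potentials $2\lambda\cos 2\pi N\theta$, in order to study the acceleration.

\item The expectation that collapses occur on smooth hypersurfaces is stated, for dissipative twist maps, in \cite[Section 6]{CCdlL20}.
\end{itemize}

Several of our tools have a long history. Induction on critical intervals goes back to Young \cite{You97}; see also \cite{Bje07,WZ15}. The large deviation estimate is that of Bourgain and Goldstein \cite{BG00}. Lemma~\ref{avalanche} is a form of the avalanche principle of Goldstein and Schlag \cite{GS01}, who also bounded the number of resonances by counting zeros \cite{GS08}. The appendix is in the spirit of Yomdin's quantitative Sard theorem \cite{Yom83}.

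\subsection{Organization of the Paper}

Section~\ref{setup} formulates and motivates the scaling laws. Section~\ref{tools} introduces the finite-time objects and one step of the iteration. The results are stated in Section~\ref{result} and proved in Section~\ref{proof}. Theorems~\ref{main} and~\ref{schrodinger} can be read right after Section~\ref{setup}. Appendix~\ref{appendix} contains an abstract transversality lemma.

\section{Setup of the Problem}\label{setup}

\subsection{Cocycles and Dominated Splittings}

Let $\T=\R/\Z$. We fix integers $1\le k<m$, a number $\rho>0$, and a frequency $\omega$ such that, for some $\kappa>0$ and $\nu\ge1$,
\begin{equation}\label{dioph}
\operatorname{dist}(n\omega,\Z)\ge\kappa|n|^{-\nu},\qquad n\ne0 .
\end{equation}
Let $\cA$ be the real Banach space of $1$-periodic $m\times m$ matrix functions that are holomorphic in $|\operatorname{Im}\theta|<\rho$, continuous on the closure, and real for real $\theta$. It carries the supremum norm and is separable.

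If $A(\theta)$ is invertible for all $\theta\in\T$, we write $A^n(\theta)=A(\theta+(n-1)\omega)\cdots A(\theta)$ and $A^{-n}(\theta)=A^n(\theta-n\omega)^{-1}$. The Lyapunov exponents $L_1\ge\dots\ge L_m$ depend continuously on $A$ \cite{AJS14}. We put
\[
\Lambda=L_1+\dots+L_k,\qquad \cG=\{A\in\cA\text{ invertible}: L_k(A)>L_{k+1}(A)\}.
\]
The set $\cG$ is open.

We call $A$ \emph{dominated} if there is a continuous invariant splitting $\R^m=E^u(\theta)\oplus E^s(\theta)$ with $\dim E^u=k$, and an $n\ge 1$, such that $|A^n(\theta)v|\le\frac12|A^n(\theta)w|$ for all unit vectors $v\in E^s(\theta)$, $w\in E^u(\theta)$. This includes the splitting into unstable and stable bundles, and the splitting into slow and fast stable bundles. Dominated cocycles form an open subset of $\cG$.

By \cite{BG09}, $A$ is dominated if and only if the ratio of singular values $\sigma_{k+1}/\sigma_k$ of $A^n(\theta)$ decays exponentially, uniformly in $\theta$. In that case $E^s(\theta)$ is the limit of the span of the last $m-k$ right singular vectors of $A^n(\theta)$. Likewise, $E^u(\theta)$ is the limit of the span of the first $k$ left singular vectors of $A^n(\theta-n\omega)$.

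We denote by $\Delta(\theta,A)$ the sine of the smallest angle between $E^u(\theta)$ and $E^s(\theta)$, and we set $\Delta(A)=\min_\theta\Delta(\theta,A)$.

\subsection{Collapses and the Scaling Laws}

A $C^2$ family $A_t\in\cA$ has a \emph{collapse} at $t_c$ if $A_t$ is dominated for all $t<t_c$ close to $t_c$, while $A_{t_c}$ belongs to $\cG$ and is not dominated. We write $\tau=t_c-t$.

As a motivation, imagine that near a point $\theta_c$ the angle is $a\tau+\frac q2(\theta-\theta_c)^2$. Each passage of an orbit near $\theta_c$ multiplies the growth by this angle. So $\Lambda$ should contain the term $\int\log(a\tau+\frac q2y^2)\,dy$, whose singular part is $2\pi\sqrt{2a\tau/q}$.

\begin{definition}[Scaling Laws]
A collapse \emph{obeys the scaling laws} if there are $\theta_c\in\T$ and positive numbers $\alpha$, $\beta$, $\alpha_n$ ($n\in\Z$) such that, as $\tau\to0^+$,
\begin{align}
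\Delta(A_t)&=\alpha\tau+o(\tau),\tag{S1}\\
\Lambda(A_t)&=\Lambda(A_{t_c})+\beta\tau^{1/2}+O(\tau^{3/4}),\tag{S2}\\
\Delta(\theta_c+n\omega+x\tau^{1/2},A_t)&=\alpha_n\Big(1+\frac{4\pi^2x^2}{\beta^2}\Big)\tau+o(\tau)\quad\text{for each }n\in\Z,\ x\in\R.\tag{S3}
\end{align}
We also require that $\alpha_n$ grows at least exponentially in $|n|$ and that $\alpha=\min_n\alpha_n$.
\end{definition}

\begin{remark}
The same $\beta$ appears in (S2) and (S3). Thus the distance from the bottom of a dip at which the angle has doubled is asymptotic to $(\Lambda(A_t)-\Lambda(A_{t_c}))/2\pi$. This relation has no free constant and can be tested numerically.
\end{remark}

\begin{definition}[Fold Surface]
Let $\Phi$ be a $C^4$ function without critical points on an open subset of $\cG$. The hypersurface $\{\Phi=0\}$ is a \emph{fold surface} if:
\begin{itemize}
\item $A$ is dominated when $\Phi(A)>0$, and is not dominated when $\Phi(A)=0$;
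\item every $C^2$ family with $\Phi(A_{t_c})=0$ and $\frac d{dt}\Phi(A_t)|_{t=t_c}<0$ obeys the scaling laws at $t_c$.
\end{itemize}
A collapse that arises from such a transversal crossing is called \emph{regular}.
\end{definition}

\subsection{The Relation with Invariant Circles}\label{circles}

Let $(\theta,x)\mapsto(\theta+\omega,F_t(\theta,x))$ be a family of analytic maps of $\T\times\R^m$, with a smooth family of analytic invariant circles $x=K_t(\theta)$. The linearization is the cocycle $A_t(\theta)=D_xF_t(\theta,K_t(\theta))$. Adding $V_t(\theta)(x-K_t(\theta))$ to $F_t$ preserves the circles and adds $V_t$ to $A_t$. So every perturbation of the cocycles comes from a perturbation of the maps.

For $m=2$ there is a second interpretation. The action of $A_t$ on lines is an analytic 2-D map of $\T\times\R P^1$. The graph of $E^u$ is an attracting invariant circle, and the graph of $E^s$ is a repelling one. The rate of normal contraction, called the dynamical average in \cite{YdlL21}, is $\lambda^*=e^{L_2-L_1}$. Since $L_1+L_2=\int\log|\det A_t|$ is $C^2$ in $t$, the scaling laws say that the two circles collide at linear speed, while
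\[
\log\lambda^*(t)=\log\lambda^*(t_c)-2\beta\tau^{1/2}+O(\tau^{3/4}),\qquad\lambda^*(t_c)<1 .
\]

\subsection{Typical Families}\label{typical}

Let $\cF=C^2([0,1],\cA)$. Following \cite{HSY92}, a Borel subset of a Banach space is \emph{shy} if some compactly supported probability measure vanishes on all its translates. Subsets of shy sets are also called shy, and their complements are called \emph{prevalent}. A shy set has empty interior.

We use an explicit measure. Let $e_j(\theta)=\cos2\pi j\theta$ for $j\ge0$ and $e_j(\theta)=\sin2\pi j\theta$ for $j<0$. Given a family $A_t$, put
\begin{equation}\label{probe}
A^p_t=A_t+\sum_{j\in\Z}e^{-j^2}(p_j+t\,p_j')\,e_j ,
\end{equation}
where all the entries of the matrices $p_j,p_j'$ are independent and uniform in $[-1,1]$. We write $p$ for the collection of these entries.

\section{Finite-Time Bundles and Critical Sets}\label{tools}

\subsection{Normalization and Conventions}\label{normalization}

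Fix $A^\circ\in\cG$ and put
\[
\gamma=\min\{1,\tfrac12(L_k-L_{k+1})(A^\circ)\},\qquad\lambda=\gamma/100 .
\]
To $A$ near $A^\circ$ we associate the cocycle $B=e^{-\Lambda(A^\circ)}\wedge^kA$. For every $\eps>0$ there are an open ball $\cU\subset\cG$ centered at $A^\circ$ and a constant $C_0$ such that, for all $A\in\cU$, $\theta\in\T$ and $n\ge0$,
\begin{equation}\label{upper}
\|B^n(\theta)\|\le C_0e^{\eps n},\qquad\|\wedge^2B^n(\theta)\|\le C_0e^{-\gamma n},\qquad|\Lambda(A)-\Lambda(A^\circ)|\le\eps .
\end{equation}
Indeed, for a continuous cocycle $X$ over an irrational rotation, $\frac1n\log\sup_\theta\|X^n(\theta)\|$ converges to the top exponent \cite{Fur97}. So at $A^\circ$ the first two bounds hold strictly, with $C_0=1$, for one large $n$. This is an open condition, and submultiplicativity gives all $n$. We take $\cU$ inside a fixed ball on which $A^{\pm1}$ are uniformly bounded on a fixed complex strip.

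The letter $C$ denotes constants that depend only on $m,\rho,\omega,A^\circ$, and \emph{not on $\eps$}. We fix $\eps$ small in terms of these constants. The number $Q$ is always assumed large, depending also on $\eps$ and $C_0$.

\subsection{The Finite-Time Bundles}

For a matrix $X$ let $r(X)=\|\wedge^2X\|/\|X\|^2$, the ratio of its two largest singular values. If $r(X)<1$, its top right and left unit singular vectors $s(X)$ and $u(X)$ are defined up to sign. Comparing two matrices with their rank one parts gives
\begin{equation}\label{product}
\Big|\frac{\|XY\|}{\|X\|\|Y\|}-|\langle s(X),u(Y)\rangle|\Big|\le r(X)+r(Y).
\end{equation}
We define
\[
s_n=s(B^n(\theta)),\qquad u_n=u(B^n(\theta-n\omega)),\qquad g_n=\langle s_n,u_n\rangle .
\]
These $k$-vectors are decomposable. The vector $u_n$ represents a $k$-plane $E^u_n$, and $s_n$ represents the orthogonal complement of an $(m-k)$-plane $E_n^s$. Let $\mathsf U$ be a matrix with orthonormal columns spanning $E_n^u$, and $\mathsf S$ a matrix with orthonormal rows and kernel $E_n^s$. Then $g_n=\pm\det(\mathsf{SU})$. We call $g_n$ the \emph{finite-time angle}.

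\begin{definition}[Growth]
The point $(\theta,A)$ has \emph{forward growth $(Q,T)$} if $\|B^n(\theta)\|\ge Q^{-1}e^{-\lambda n}$ for $0\le n\le T$. It has \emph{backward growth} if the same holds for $B^n(\theta-n\omega)$, and \emph{growth} if both hold. We allow $T=\infty$, and we put $n_Q=\lceil\lambda^{-1}\log Q\rceil$.
\end{definition}

The quantities $s_n,u_n,g_n$ depend on $(\theta,A)$ through the sequence $\mathbf a=(A(\theta+i\omega))_{i\in\Z}\in\ell^\infty$. We write $|f|_4$ for the largest norm of the derivatives of $f$ of orders $0,\dots,4$ at the point under consideration. The derivatives may be taken in $\mathbf a$ or in $(\theta,A)$.

We also need versions of the planes that are transported exactly by the dynamics. Freeze the plane $F=A^n(\theta)E^s_n$. For $\mathbf a'$ near $\mathbf a$, let $\tilde s_n(\mathbf a')$ be the unit vector associated with $\tilde E^s_n=(a'_{n-1}\cdots a'_0)^{-1}F$. Define $\tilde u_n$ and $\tilde E^u_n$ symmetrically, by pushing forward the frozen plane $A^{-n}(\theta)E_n^u$.

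\begin{lemma}\label{directions}
Suppose that $(\theta,A)\in\T\times\cU$ has forward growth $(Q,T)$, and let $n_Q\le n\le n'\le T$. Then $s_n$ and $s_{n'}$ are defined and analytic near this point. With suitable signs,
\[
r(B^n(\theta))\le e^{-\gamma n/2},\qquad|s_n|_4\le Q^C,\qquad|s_{n'}-s_n|_4+|\tilde s_n-s_n|_4\le e^{-\gamma n/2}.
\]
The analogous bounds hold for $u_n$ under backward growth. Under both hypotheses, $|g_n|_4\le Q^C$ and $|g_{n'}-g_n|_4\le e^{-\gamma n/2}$.
\end{lemma}

\begin{proof}
Since $Q\le e^{\lambda n}$, we have $\|B^n\|\ge e^{-2\lambda n}$. Let $\mathbf a'$ be a complex sequence with $\|\mathbf a'-\mathbf a\|\le e^{-5\lambda n}$, and let $X$ be the product $B^n$ formed from $\mathbf a'$. Expand $X$ and $\wedge^2X$ in powers of the perturbation of the factors, and apply \eqref{upper} to the unperturbed stretches. This gives
\begin{gather*}
\|X-B^n\|\le C_0e^{\eps n}\big((1+CC_0e^{-5\lambda n})^n-1\big)\le e^{-\lambda n}\|B^n\|,\\
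\|\wedge^2X\|\le2C_0e^{-\gamma n}\le e^{-95\lambda n}\|B^n\|^2 .
\end{gather*}
So $X^\top X/\|B^n\|^2$ stays close to a fixed projection of rank one. Hence $s_n$ extends holomorphically to this ball, as a bounded eigenvector with $s_n^\top s_n=1$.

This eigenvector has the form $X^\top\xi$ with $|\xi|\le C/\|B^n\|$. So does the extension of $\tilde s_n$. If $n<T$, so does the extension of $s_{n+1}$, on the ball of radius $e^{-5\lambda(n+1)}$. The exterior product of two vectors of this form has norm at most $Ce^{-95\lambda n}$. As they are normalized, they differ by at most $Ce^{-95\lambda n}$ after a choice of sign. Cauchy estimates give
\[
|s_{n+1}-s_n|_4+|\tilde s_n-s_n|_4\le Ce^{-75\lambda n},\qquad|s_{n_Q}|_4\le CQ^{20},
\]
and we sum over $n$. The map $(\theta,A)\mapsto\mathbf a$ has bounded derivatives, so passing to these variables only changes $C$.

Transposing and reversing time exchanges $s$ and $u$. The bounds for $g$ follow from the Leibniz rule and $Q^{20}\le e^{20\lambda n}$.
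\end{proof}

\begin{remark}\label{true}
If $A\in\cU$ is dominated, then $s_n,u_n,g_n$ converge to the corresponding quantities $s,u,g$ of the invariant splitting, and $g\neq0$. Moreover
\begin{equation}\label{formula}
\Lambda(A)-\Lambda(A^\circ)=\int_\T\log|B(\theta)u(\theta)|\,d\theta .
\end{equation}
By unique ergodicity, $\|B^n(\theta)\|\ge ce^{-2\eps n}$, with $c>0$ uniform in $\theta$ and locally uniform in $A$. So the convergence is locally $C^4$. Consequently, at a point with growth $(Q,\infty)$, the bounds of Lemma~\ref{directions} apply to $s,u,g$, with $n'=\infty$. The same holds for $s$ or $u$ alone under one-sided growth.
\end{remark}

\subsection{One Step of the Iteration}

\begin{definition}[Critical Sets]
A set $S\subset\T$ is \emph{$(Q,\mu)$-critical} for $A$ if
\[
\|B^n(\theta)\|\ge Q^{-1}e^{-\mu n}\quad\text{whenever}\quad\theta+i\omega\notin S\text{ for }0<i<n .
\]
It is \emph{$T$-sparse} if $S\cap(S+i\omega)=\emptyset$ for $0<i\le T$.
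\end{definition}

A set remains critical if we enlarge it, or if we increase $Q$ or $\mu$. Let $\mu\le\lambda$. Then the points of a $T$-sparse critical set have growth $(Q,T)$. If the empty set is critical, then $A$ is dominated, by \eqref{upper} and the criterion of \cite{BG09}.

\begin{lemma}\label{avalanche}
Let $Z_1,\dots,Z_l$, with $l\ge2$, be real matrices such that $\|Z_i\|\le1$, $\|Z_{i+1}Z_i\|\ge\delta$ and $\|\wedge^2Z_i\|\le\delta^2/4$. Then $\|Z_l\cdots Z_1\|\ge(\delta/2)^{l-1}$.
\end{lemma}

\begin{proof}
The identity $\langle a,Zb\rangle\langle c,Zd\rangle-\langle a,Zd\rangle\langle c,Zb\rangle=\langle a\wedge c,\wedge^2Z(b\wedge d)\rangle$, with $a=X^\top x$ and $d=Yy$, yields
\[
\|XZ\|\|ZY\|\le\|XZY\|\|Z\|+\|X\|\|Y\|\|\wedge^2Z\| .
\]
For $w_i=\|Z_i\cdots Z_1\|$ this gives $\delta w_i\le w_{i+1}+\frac{\delta^2}4w_{i-1}$. Since $w_2\ge\delta\ge\delta w_1$, induction shows that $w_{i+1}\ge\frac\delta2w_i$.
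\end{proof}

\begin{lemma}\label{removal}
Let $S$ be $(Q,\mu)$-critical for $A\in\cU$, with $\mu\le\lambda$.
\begin{itemize}
\item[(a)] If $\theta$ has growth $(Q,T)$ with $T\ge n_Q$, and $\theta+i\omega\notin S$ for $|i|<n_Q$, then $|g_T(\theta)|\ge Q^{-7}$.
\item[(b)] If $S$ is $T$-sparse and $T\ge(\log Q)^2$, then $S'=\{\theta\in S:|g_T(\theta)|<1/Q\}$ is $(Q^{C_1},\mu+3/\log Q)$-critical. The constant $C_1\ge1$ does not depend on $\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take $n=n_Q$, $X=B^n(\theta)$ and $Y=B^n(\theta-n\omega)$. Then
\[
\frac{\|XY\|}{\|X\|\|Y\|}\ge Q^{-1}C_0^{-2}e^{-4\lambda n}\ge Q^{-6}.
\]
The errors in \eqref{product} and in Lemma~\ref{directions} add up to at most $3Q^{-50}$.

(b) Consider an orbit segment of length $n$ whose interior points avoid $S'$. We may assume that some of them lie in $S$. They cut $B^n$ into at most $n/T+2$ factors $X_i$. If $X_i$ has length $n_i$, then $\|X_i\|\ge Q^{-1}e^{-\mu n_i}$. Only the first and the last factor can be shorter than $n_Q$. If so, we discard them, at the cost of a factor $C^{n_Q}\le Q^C$.

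For the remaining factors, Lemma~\ref{directions} gives $r(X_i)\le Q^{-50}$. It also shows that, at the point between $X_i$ and $X_{i+1}$, the vectors $s(X_{i+1})$ and $u(X_i)$ are within $Q^{-50}$ of $\pm s_T$ and $\pm u_T$. There $|g_T|\ge1/Q$. By \eqref{product}, Lemma~\ref{avalanche} applies to $Z_i=X_i/\|X_i\|$ with $\delta=1/(2Q)$. Hence $\|B^n\|\ge Q^{-C}(4Q^2)^{-n/T-2}e^{-\mu n}$.
\end{proof}

\section{Statement of the Analytical Results}\label{result}

\begin{theorem}\label{main}
Let $\omega$ satisfy \eqref{dioph}, and let $1\le k<m$ and $\rho>0$ be arbitrary.
\begin{itemize}
\item[(a)] For every family outside a shy and meagre subset of $\cF$, all collapses are regular. In particular, they obey the scaling laws \textup{(S1)--(S3)}.
\item[(b)] Let $\cO\subset\cF$ be the open set of families with values in $\cG$ for which $A_0$ is dominated. Consider those which are dominated for all $t$, or whose first collapse is regular and occurs at some $t_c<1$. They form an open and dense subset of $\cO$, whose complement in $\cO$ is shy.
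\end{itemize}
\end{theorem}

Schr\"odinger cocycles form a shy set, so they need their own statement. Let
\[
(H_\theta\psi)_n=\psi_{n+1}+\psi_{n-1}+v(\theta+n\omega)\psi_n,\qquad A_E=\begin{pmatrix}E-v&-1\\1&0\end{pmatrix}.
\]
The cocycle $A_E$ is dominated exactly when $E$ is outside the spectrum of $H_\theta$ \cite{Joh86}.

\begin{theorem}\label{schrodinger}
Let $\omega$ satisfy \eqref{dioph}. The following holds for every $v$ outside a shy and meagre subset of the Banach space of real analytic potentials on the strip of width $\rho$.

Let $E_c$ be an endpoint of a bounded or unbounded spectral gap, with $L_1(A_{E_c})>0$. Then the scaling laws hold as $E\to E_c$ from inside the gap, with $\tau=|E-E_c|$. Moreover, $E_c$ is an eigenvalue of $H_{\theta_c}$, with an exponentially decaying eigenfunction.
\end{theorem}

Both theorems rest on the following a-posteriori result, in which $\cU$ and $\eps$ are as in Section~\ref{normalization}.

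\begin{theorem}\label{aposteriori}
Let $Q$ be large and $(\log Q)^3\le T\le Q$. Let $S$ be $T$-sparse, $I\subset S$ a closed interval, and $\cN\subset\cU$ an open ball. Assume that for all $A\in\cN$:
\begin{enumerate}
\item $S$ is $(Q,25\eps)$-critical;
\item $|g_T|\ge1/Q$ on $S\setminus I$;
\item for a continuous choice of sign on $I\times\cN$, we have $\partial_\theta^2g_T\ge1/Q$ on $I$, $g_T\ge1/Q$ at both ends of $I$, and $\min_Ig_T\le1/(2Q)$.
\end{enumerate}
Then there is $\Phi\in C^4(\cN)$ with $\|\Phi-\min_Ig_T\|_{C^1}\le e^{-\gamma T/4}$ whose restriction to $\{D\Phi\ne0\}$ defines a fold surface.
\end{theorem}

\begin{remark}
There are open sets of families in which a collapse must occur. Take $v=4\cos2\pi\theta$ and let $E$ run over $[-10,10]$. Then $L_1\ge\log2$ throughout \cite{Her83}. The cocycle is dominated at both ends. It reverses the orientation of $E^u$ at one end and preserves it at the other. Hence every nearby family has a collapse.
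\end{remark}

\begin{remark}
The exceptional set in Theorem~\ref{main} is not empty. Replacing $\tau$ by $\tau^3$ in a regular collapse changes the exponents to $3$ and $3/2$.
\end{remark}

\section{Proof of the Analytical Results}\label{proof}

Sections~\ref{construction} and~\ref{laws} prove Theorem~\ref{aposteriori}. Sections~\ref{initial}--\ref{continuation} show that typical families meet its hypotheses. Section~\ref{schr} treats Schr\"odinger operators.

\subsection{The Construction of $\Phi$}\label{construction}

Put $Q_0=Q$, $T_0=T$ and
\[
\delta_j=Q_j^{-2\nu-3},\qquad Q_{j+1}=\delta_j^{-C_1},\qquad T_{j+1}=\lceil Q_j\rceil .
\]
Then $T_j\ge(\log Q_j)^3$ for all $j$. In particular, $e^{-\eps T_j}$ is smaller than any fixed power of $1/Q_j$.

Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$, and compactly supported in $(-2,2)$. Start with $G_0=g_T$ on $\Omega_0=I\times\cN$, and with $S_0(A)=S$. Given $G_j$, define $\Phi_j(A)=\min_IG_j(\cdot,A)$ and
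\begin{gather*}
\Omega_{j+1}=\{(\theta,A)\in I\times\cN:\ \Phi_j(A)>-2\delta_j,\ G_j(\theta,A)<2\delta_j\},\\
G_{j+1}=G_j+\chi(G_j/\delta_j)\,\chi(\Phi_j/\delta_j)\,(g_{T_{j+1}}-g_{T_j}).
\end{gather*}
The last term is taken to be zero outside $\Omega_{j+1}$. Signs are fixed by keeping $s_n,u_n$ close to $s_T,u_T$. Let $S_{j+1}(A)=\{\theta:(\theta,A)\in\Omega_{j+1}\}$, and put $\mu=27\eps$.

\begin{lemma}\label{induction}
For every $j\ge0$:
\begin{itemize}
\item[(i)] $\Omega_{j+1}\subset\Omega_j$, and $G_j=g_{T_j}$ on $\Omega_{j+1}$.
\item[(ii)] If $\Phi_j(A)>-2\delta_j$, then $S_{j+1}(A)$ is an interval, possibly empty. It is $T_{j+1}$-sparse and $(Q_{j+1},\mu_{j+1})$-critical, where $\mu_{j+1}=25\eps+\sum_{i\le j}3/\log Q_i\le26\eps$.
\item[(iii)] On $\Omega_{j+1}$, both $\|B^n(\theta)\|$ and $\|B^n(\theta-n\omega)\|$ are at least $Q^{-1}e^{-\mu n}$ for $n\le T_{j+1}$.
\item[(iv)] $\|G_{j+1}-G_j\|_{C^4}\le e^{-\gamma T_j/3}$.
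\end{itemize}
\end{lemma}

\begin{proof}
Assume the statements for smaller indices. Then $\|G_j\|_{C^4}\le Q^C$ and $\partial^2_\theta G_j\ge1/(2Q)$, and the minimum of $G_j(\cdot,A)$ is interior to $I$. The minimum point is a $C^3$ function of $A$, and $D\Phi_j$ equals $D_AG_j$ at that point. Hence $\|\Phi_j\|_{C^4}\le Q^C$.

(i) This is clear for $j=0$. For $j\ge1$, on $\Omega_{j+1}$ both $|G_{j-1}|$ and $|\Phi_{j-1}|$ are at most $2\delta_j+e^{-\gamma T_{j-1}/3}<\delta_{j-1}$. So the point lies in $\Omega_j$, and the cut-offs of the previous step equal $1$ there.

(ii) If $j\ge1$, the hypothesis implies $\Phi_{j-1}(A)>-2\delta_{j-1}$. So for every $j\geq 0$ the set $S_j(A)$ is $T_j$-sparse and critical. We claim that
\[
\{\theta\in S_j(A):|g_{T_j}|<\delta_j\}\subset S_{j+1}(A).
\]
For $j=0$ this follows from assumption (2). For $j\ge1$ it holds because $|G_j-g_{T_j}|\le|g_{T_j}-g_{T_{j-1}}|\le\delta_j$ on $\Omega_j$. Now Lemma~\ref{removal}(b), with $1/\delta_j$ in place of $Q$, gives criticality.

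By convexity, $S_{j+1}(A)$ is an interval of length at most $8(Q\delta_j)^{1/2}\le8Q_j^{-\nu-1}<\kappa T_{j+1}^{-\nu}$. So it is $T_{j+1}$-sparse.

(iii) The point $\theta$ lies in each of the sparse critical sets $S_i(A)$, $i\le j+1$. For $n\le T_0$ use $S_0(A)$. For $T_{i-1}<n\le T_i$ use $S_i(A)$, together with $Q_i\le e^{\eps T_{i-1}}\le e^{\eps n}$.

(iv) By (iii) and Lemma~\ref{directions}, $|g_{T_{j+1}}-g_{T_j}|_4\le e^{-\gamma T_j/2}$ on the open set $\Omega_{j+1}$. The product of the cut-offs is supported in $\Omega_{j+1}$ and has $C^4$ norm at most $Q^C\delta_j^{-4}$.
\end{proof}

Let $G=\lim G_j$ and $\Phi=\min_IG$, and let $\theta(A)$ be the minimum point. As above, $\Phi$ is $C^4$, and $\|\Phi-\Phi_0\|_{C^1}\le Q^Ce^{-\gamma T/3}\le e^{-\gamma T/4}$. Also $|G-G_j|<\delta_j$. So (ii) applies for all $j$ whenever $\Phi(A)\ge0$.

If $\Phi(A)>0$, then $S_j(A)$ is empty for large $j$, and $A$ is dominated. If $\Phi(A)=0$, then $(\theta(A),A)$ lies in every $\Omega_j$, and $g_{T_j}(\theta(A),A)\to0$. By Remark~\ref{true}, $A$ is not dominated.

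\subsection{The Scaling Laws}\label{laws}

Let $A_t$ be a $C^2$ family with $\Phi(A_{t_c})=0$ and $a=-\frac d{dt}\Phi(A_t)|_{t=t_c}>0$. Write
\[
A_c=A_{t_c},\qquad\theta_c=\theta(A_c),\qquad q=\partial_\theta^2G(\theta_c,A_c)>0,\qquad\beta=2\pi\sqrt{2a/q}.
\]
Let $\varphi=\Phi(A_t)=a\tau+O(\tau^2)$, with $\tau>0$ small. We have $\theta(A_t)=\theta_c+O(\tau)$. With $y=\theta-\theta(A_t)$, Taylor's formula and convexity give
\begin{equation}\label{taylor}
G(\theta,A_t)=\big(a\tau+\tfrac q2y^2\big)\big(1+O(\tau+|y|)\big)\ge c(\tau+y^2),\qquad\partial_tG=-a+O(\tau+|y|).
\end{equation}
In this subsection, $c$, $n_0$ and the constants in $O(\cdot)$ may depend on everything except $t$ and $\theta$. We write $O(\varphi^\infty)$ for a quantity that is $O(\varphi^n)$ for all $n$.

\subsubsection{The Choice of Scale}
Let $j$ be the largest index with $Q_j\le\varphi^{-\eps}$, and let $J=S_j(A_t)$. Then $T_{j-1}\ge\varphi^{-c}$. The interval $J$ shrinks to $\theta_c$ as $\tau\to0$. It contains $\{|y|\le\varphi^\eps\}$, because $\delta_{j-1}\ge\varphi^\eps$.

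On $J$ we have $g_{T_j}=G+O(\varphi^\infty)\ge\varphi/2$. Lemma~\ref{removal}(b), with $2/\varphi$ in place of $Q$, shows that the empty set is $(\varphi^{-C},\mu)$-critical. Put $N=\lceil C_2\log(1/\varphi)\rceil$, with $C_2$ large and independent of $\eps$. Since $\mu\le\lambda/2$, we get
\begin{equation}\label{global}
\|B^n(\theta)\|\ge e^{-\lambda n}\qquad\text{for all }\theta\in\T,\ n\ge N .
\end{equation}
Note that $2N\le T_j$ and $e^{\mu N}\le\varphi^{-C\eps}$. Combining \eqref{global} with Lemmas~\ref{directions}, \ref{removal}(a) and~\ref{induction}, we obtain two facts about the invariant bundles of $A_t$.

\begin{itemize}
\item[(F1)] The points of $J$ have growth $(Q,\infty)$. Hence $|g-G|_4=O(\varphi^\infty)$ on $J$. Also, $s$ and $u$ are within $e^{-\gamma n/2}$ of $s_n$ and $u_n$ there, for all $n\ge n_Q$. So as $\tau\to0$ they converge, uniformly on $J$, to $s_c=\lim s_n(\theta_c,A_c)$ and $u_c=\lim u_n(\theta_c,A_c)$.

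\item[(F2)] If $\theta-i\omega\notin J$ for $0<i<N$, then $\theta$ has backward growth $(\varphi^{-\eps},\infty)$, so $|u|_4\le\varphi^{-C\eps}$. The symmetric statement holds for $s$. If $\theta+i\omega\notin J$ for all $|i|<N$, then $|g(\theta)|\ge\varphi^{7\eps}$.
\end{itemize}

\subsubsection{The Orbits that Leave $J$}
Let $\theta\in J$ and $\theta'=\theta+n\omega$, with $n_0\le n\le N$ and $n_0$ large. Put $b^u_n=|B^n(\theta)u(\theta)|$ and $b^s_n=|B^n(\theta)^\top s(\theta')|$. The invariance of the bundles gives
\begin{equation}\label{transport}
b^u_n\,|g(\theta')|=b^s_n\,g(\theta).
\end{equation}
By Lemma~\ref{directions}, $b_n^u\le C_0e^{\eps n}(g(\theta)+2e^{-\gamma n/2})$.

To bound $b^s_n$ from below, note that for $i\le N$ Lemma~\ref{induction}(iii) gives
\[
\|B^i(\theta')\|\ge\|B^{n+i}(\theta)\|/\|B^n(\theta)\|\ge e^{-\lambda n}e^{-\mu i}.
\]
Together with \eqref{global}, this says that $\theta'$ has forward growth $(e^{\lambda n},\infty)$. So Lemma~\ref{directions} applies to $B^n(\theta')$, and
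\[
Q^{-1}e^{-2\mu n}\le\|B^{2n}(\theta)\|\le\|B^n(\theta')\|\big(b^s_n+2e^{-\gamma n/2}\|B^n(\theta)\|\big).
\]
By \eqref{upper}, it follows that
\begin{equation}\label{bs}
b^s_n\ge e^{-3\mu n}.
\end{equation}
Since $g(\theta)\ge\varphi/2$, \eqref{transport} now gives $|g(\theta')|\ge\min\{e^{-4\mu n},\varphi e^{\gamma n/4}\}$. The same argument applies in backward time. Adding (F2), we conclude that for every $n_1\ge n_0$,
\begin{equation}\label{far}
|g|\ge\min\{\varphi^{1/2},\varphi e^{\gamma n_1/4}\}\qquad\text{outside }\bigcup_{|n|<n_1}(J+n\omega).
\end{equation}

\subsubsection{The Angle}
The projection onto $E^u$ along $E^s$ is $\Pi=\mathsf U(\mathsf{SU})^{-1}\mathsf S$, and $\|\Pi\|=1/\Delta$. The matrix
\[
\Xi=\mathsf U\operatorname{adj}(\mathsf{SU})\,\mathsf S=\pm g\,\Pi
\]
is, up to sign, a continuous function of the two planes, even when they meet. Since $\|\Xi\|\le1$, we have $\Delta\ge|g|$.

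Let $\Xi_c$ be its value at $(s_c,u_c)$. We claim that $\Xi_c\ne0$. Otherwise the differential of $\det(\mathsf{SU})$ would vanish at this pair of planes. The derivatives of $s_n$ and $u_n$ at $(\theta_c,A_c)$ are bounded, so we would get $D\Phi(A_c)=\lim_j D_Ag_{T_j}(\theta_c,A_c)=0$. This contradicts $a>0$.

By invariance, for $\theta\in J$,
\[
\Delta(\theta+n\omega,A_t)=\frac{g(\theta)}{\|A_t^n(\theta)\,\Xi\,A_t^n(\theta)^{-1}\|}.
\]
For fixed $n$, (F1) shows that the denominator converges uniformly on $J$. Define
\begin{equation}\label{alphan}
\alpha_n=a\big/\|A_c^n(\theta_c)\,\Xi_c\,A_c^n(\theta_c)^{-1}\| .
\end{equation}
Then \eqref{taylor} gives (S3), because $q/(2a)=4\pi^2/\beta^2$. It also gives $\min_{J+n\omega}\Delta=\alpha_n\tau+o(\tau)$. By \eqref{far}, $\alpha_n\ge ae^{\gamma|n|/4}$ for $|n|\ge n_0$, and only finitely many $n$ compete for the global minimum. This proves (S1).

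\subsubsection{The Lyapunov Exponents}
The intervals $J+n\omega$, $0\le n<N$, are disjoint. Let $J'$ be the complement of their union. By \eqref{formula} and \eqref{transport},
\[
\Lambda-\Lambda(A^\circ)=\int_J\log g+\int_J\big(\log b^s_N-\log|g(\cdot+N\omega)|\big)+\int_{J'}\log|Bu| .
\]
This identity remains true for nearby $t$ with $J$ and $N$ held fixed, so we may differentiate it.

Apply (F2) on $J'$ and on $J+N\omega$, and use \eqref{bs} and $\|\partial_tB^N\|=O(Ne^{\eps N})$. The derivatives of the last two integrals are then $O(\varphi^{-C\eps})$. For the first integral, (F1) and \eqref{taylor} give
\[
\int_J\frac{\partial_tg}g\,d\theta=-\int_\R\frac{a\,dy}{a\tau+\frac q2y^2}+O(\varphi^{-\eps})+O\Big(\int_{-1}^1\frac{\tau+|y|}{\tau+y^2}\,dy\Big).
\]
As $C\eps\le1/4$, we obtain $\frac d{dt}\Lambda(A_t)=-\frac\beta2\tau^{-1/2}+O(\tau^{-1/4})$. Since $\Lambda$ is continuous at $A_c$, integration gives (S2). This completes the proof of Theorem~\ref{aposteriori}. \qed

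\subsection{The Existence of a Sparse Critical Set}\label{initial}

\begin{lemma}\label{sparse}
For every integer $K\ge2$ there is an integer $K'$ such that the following holds for all large $\ell$ and all $A_*\in\cU$. There are an integer $R\in[\ell,\ell^{K'}]$ and finite unions of closed intervals $S\subset\hat S$, possibly empty, such that:
\begin{itemize}
\item $\hat S$ is $R^K$-sparse and contains the $e^{-\ell}$-neighborhood of $S$;
\item $S$ is $(e^{R^2},25\eps)$-critical for every $A\in\cU$ with $\|A-A_*\|\le e^{-\ell}$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: large deviations.} Let $f_n=\frac1n\log\|B_*^n\|$ and $\sigma=1/(4\nu)$. We recall from \cite{BG00} why, for large $n$,
\begin{equation}\label{ldt}
\operatorname{Leb}\{f_n<-3\eps\}\le\exp(-n^\sigma).
\end{equation}
The mean of $f_n$ is at least $-\eps$. The function $f_n$ is subharmonic, with $|f_n|\le C$ on a fixed strip. This implies $|\hat f_n(j)|\le C/|j|$ \cite[Chapter 4]{Bou05}.

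We have $|f_n(\theta+\omega)-f_n(\theta)|\le C/n$. So $f_n$ is within $\eps$ of its average over $n'=\lfloor\eps n/C\rfloor$ consecutive shifts. The $j$-th Fourier coefficient of this average is at most $C|j|^{-1}\min\{1,(n'\operatorname{dist}(j\omega,\Z))^{-1}\}$.

By \eqref{dioph}, the integers $j$ with $\operatorname{dist}(j\omega,\Z)<(n')^{-1/2}$ are at least $(n')^{2\sigma}/C$ apart. So the modes $0<|j|\le\exp(2n^\sigma)$ contribute at most $C(n')^{-2\sigma}n^\sigma\le\eps/2$. The remaining modes have squared $L^2$ norm at most $C\exp(-2n^\sigma)$. Chebyshev's inequality gives \eqref{ldt}.

\emph{Step 2: there are boundedly many clusters.} The sum of the squares of the entries of $B_*^{4\ell}$ is holomorphic and bounded by $e^{C\ell}$ on the strip. So on $\T$ it is within $e^{-\ell}$ of a trigonometric polynomial of degree $C\ell$. Let $X$ be the set where this polynomial is less than $e^{-28\eps\ell}$. Then
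\[
\{f_{4\ell}<-4\eps\}\subset X\subset\{f_{4\ell}<-3\eps\}.
\]
Hence $X$ consists of at most $C\ell$ intervals, each of length at most $\varrho=\exp(-\ell^\sigma)$.

Let $Y=\{\theta:\|B_*^{2\ell}(\theta)\|<e^{-20\eps\ell}\}$. If $\theta\in Y$ and $0\le i\le2\ell$, then \eqref{upper} gives $\|B_*^{4\ell}(\theta-i\omega)\|<e^{-16\eps\ell}$, so $\theta-i\omega\in X$.

Choose a maximal collection of points $x_b\in Y$ such that all the points $x_b-i\omega$, $0\le i\le2\ell$, are more than $\varrho$ apart. These points lie in different intervals of $X$. Hence there are at most $C$ points $x_b$. By maximality and \eqref{dioph}, with $R=2\ell$,
\begin{equation}\label{cover}
Y\subset\bigcup_b\bigcup_{|i|\le R}\big([x_b-\varrho,x_b+\varrho]+i\omega\big).
\end{equation}

\emph{Step 3: merging the clusters.} Suppose that $x_b$ is within $4\varrho$ of $x_{b'}+i\omega$, for some $b'\ne b$ and $|i|\le R^K$. Then delete $x_b$ and replace $(R,\varrho)$ by $(R+R^K,5\varrho)$. This preserves \eqref{cover}.

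The process stops after at most $C$ steps. At the end $R\le\ell^{K'}$ and $4\varrho\le C\exp(-\ell^\sigma)<\kappa R^{-K\nu}$. Put
\[
S=\bigcup_b[x_b-\varrho,x_b+\varrho],\qquad\hat S=\bigcup_b[x_b-2\varrho,x_b+2\varrho].
\]
The stopping rule and \eqref{dioph} show that $\hat S$ is $R^K$-sparse.

\emph{Step 4: criticality.} Suppose that $\theta+i\omega\notin S$ for $0<i<n$. By \eqref{cover}, $\theta+i\omega\notin Y$ for $R<i<n-R$. We may assume $n\ge6R$. Discard at most $2R$ factors at each end of $B^n(\theta)$, at the cost of $e^{CR}$. What remains is a product of blocks $X_i$ of length $\ell$, each starting outside $Y$.

By \eqref{upper}, $\|B^{2\ell}-B_*^{2\ell}\|\le CC_0^2\ell e^{2\eps\ell}e^{-\ell}$. Hence $\|X_{i+1}X_i\|\ge\frac12e^{-20\eps\ell}$. Lemma~\ref{avalanche} applies to $Z_i=e^{-2\eps\ell}X_i$ with $\delta=\frac12e^{-24\eps\ell}$. It gives $\|B^n(\theta)\|\ge e^{-CR}e^{-25\eps n}$.
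\end{proof}

\subsection{The Non-degeneracy Conditions}\label{nondegeneracy}

Fix a family in $\cF$ and an interval $[t_0,t_1]\subset[0,1]$, and consider the random family \eqref{probe}. Let $\cU'$ be the ball concentric with $\cU$ of half its radius. The integer $\ell$ will be large, depending on all the other choices.

Cut $[t_0,t_1]$ into $\lceil e^{2\ell}\rceil$ equal intervals. Do the same with the range of each entry of $p_j,p_j'$ with $|j|\le\ell$. This divides the space of $p$ into \emph{cells}. When $t$ ranges over one interval $[t^-,t^+]$ and $p$ over one cell, $A^p_t$ varies by less than $\frac12e^{-\ell}$.

We call such a pair of an interval and a cell \emph{relevant} if $A^p_t$ takes some value $A_*\in\cU'$ on it. For each relevant pair we fix one such $A_*$. We apply Lemma~\ref{sparse} to it with $K=6D^4$, where $D$ is a large integer chosen in Lemma~\ref{conditions}. Put
\[
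T=R^K,\qquad T^*=\ell^{KK'},\qquad H_0=e^{R^2},\qquad H_{i+1}=\exp\big((\log H_i)^D\big),\qquad h_i=1/H_i .
\]
Each $H_{i+1}$ exceeds any fixed power of $H_i$, and $(\log H_4)^3=T\le T^*$. The number $T^*$ is the same for all pairs, whereas $R$ is not.

From now on $g$ stands for $g_T(\theta,A^p_t)$, with $\theta\in\hat S$. Its derivatives are denoted by subscripts. By Lemmas~\ref{directions} and~\ref{removal}(a),
\begin{equation}\label{outside}
|g_T|_4\le H_0^C\ \text{ on }\hat S,\qquad|g|\ge H_0^{-7}\ \text{ on }\hat S\setminus S .
\end{equation}

The space of pairs of planes is covered by the sets $\{|z|_\infty\le1\}$ of finitely many standard affine charts $z\in\R^{2k(m-k)}$. We modify each chart outside $\{|z|_\infty\le2\}$, so that it becomes a globally defined smooth map. Evaluating it at $(E^u_T,E^s_T)$ gives a function $z=(z^u,z^s)$ of $(\theta,t,p)$. Its \emph{jet} is
\[
\mathbf j(\theta,t,p)=(z,z_\theta,z_{\theta\theta},z_t).
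\]

\begin{lemma}\label{submersion}
Let $i\in\{0,2\}$ and $N=\lceil(\log H_i)^2\rceil$. Let $\theta,\theta'\in S$ be at distance at least $h_i$, let $\bar t\in[t^-,t^+]$, and let $p$ lie in the cell. Choose charts in which $|z|_\infty\le1$ at $(\theta,\bar t,p)$ and at $(\theta',\bar t,p)$, respectively.

Then the derivative of $(\mathbf j(\theta,\bar t,p),\mathbf j(\theta',\bar t,p))$ with respect to the $p_j,p'_j$ with $|j|\le N^C$ has a right inverse of norm at most $\exp(N^C)$. The same holds for $\mathbf j(\theta,\bar t,p)$ alone, at any $\theta\in S$. The constant $C$ does not depend on $D$.
\end{lemma}

\begin{proof}
Consider variations $\delta A=V+(t-\bar t)W$ of the family. Let $\tilde{\mathbf j}$ be the jet formed from $(\tilde E^u_N,\tilde E^s_N)$. By Lemma~\ref{directions}, used in the variable $\mathbf a$, the variations of $\mathbf j$ and $\tilde{\mathbf j}$ differ by at most
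\begin{equation}\label{truncation}
H_0^Ce^{-\gamma N/2}\big(\|V\|_{C^2(\T)}+\|W\|_{C^2(\T)}\big).
\end{equation}

Call the points $\theta+n\omega$ and $\theta'+n\omega$ with $|n|\le N$ the \emph{sites}. They are at least $h_i$ apart. This follows from \eqref{dioph}, the hypothesis, and the first property of $\hat S$ in Lemma~\ref{sparse}. The variation of $\tilde{\mathbf j}$ at $\theta$ is a linear function, of norm at most $H_0^C$, of the \emph{data} $(V,V',V'',W)$ at the sites of the orbit of $\theta$.

Suppose that the data vanish at all sites except $\theta$. Then only the jet of $\tilde E^s_N$ at $\theta$ changes. This plane is moved by the infinitesimal action of $-A^{-1}\delta A$. So $\delta\tilde z^s=\mathcal L(\theta,t)\,\delta A$, where the linear map $\mathcal L$ has derivatives bounded by $H_0^C$. Since $GL(m,\R)$ acts transitively on the compact Grassmannian, $\mathcal L$ has a bounded right inverse. The Leibniz rule gives a triangular system for the jet. Hence any unit variation of the jet of $\tilde z^s$ is produced by data of size $H_0^C$ at $\theta$.

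In the same way the site $\theta-\omega$ controls the jet of $\tilde z^u$. The sites $\theta'$ and $\theta'-\omega$ control the jets at $\theta'$.

It remains to realize such data by trigonometric polynomials. Let $y$ be one of these four sites. By \eqref{dioph}, at most one other site $y'$ is at distance less than $\frac\kappa2(2N)^{-\nu}$ from $y$. Consider
\[
x\mapsto\cos^{2n_*}\!\big(\pi(x-y)\big)\,\frac{\sin^4\pi(x-y')}{\sin^4\pi(y-y')},\qquad n_*=\lceil N^{2\nu+2}\rceil,
\]
omitting the quotient if there is no $y'$. Multiplying by matrix trigonometric polynomials of degree one, we obtain $V$ and $W$ with the prescribed data at $y$. Their $C^2(\T)$ norms are at most $H_i^C$. Their data at all other sites are at most $H_i^Ce^{-N}$.

Together with \eqref{truncation}, this gives a right inverse up to an error $H_i^Ce^{-\gamma N/2}<\frac12$. A Neumann series corrects the error. The polynomials have degree at most $n_*+3$. So their coordinates in \eqref{probe} are at most $H_i^Ce^{(n_*+3)^2}\le\exp(N^C)$.
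\end{proof}

\begin{lemma}\label{conditions}
Let $D$ be large. For every relevant pair, the following conditions hold with probability at least $1-e^{-\ell^2/2}$, conditionally on the cell. In them $\theta,\theta'\in\hat S$ and $t\in[t^-,t^+]$.
\begin{itemize}
\item[(N1)] $|g|+|g_\theta|+\min\{|g_{\theta\theta}|,|g_t|\}\ge h_1$.
\item[(N2)] $(|g|+|g_\theta|)(\theta,t)+(|g|+|g_\theta|)(\theta',t)\ge h_3$ whenever $\operatorname{dist}(\theta,\theta')\ge h_2$.
\item[(N3)] $|g|+|g_\theta|\ge h_1$ when $t=t^\pm$.
\item[(N4)] $|g(\theta,t^-)|+|g(\theta',t^-)|\ge h_1$ whenever $\theta'=\theta+n\omega$ with $0<|n|\le T^*$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{outside}, we need only consider $\theta,\theta'\in S$. In a chart, $g=\pm w(z)P(z)$, where $w$ is smooth and positive and $P$ is a polynomial. The derivatives $P_\theta,P_{\theta\theta},P_t$ of $P(z(\theta,t))$ are polynomials in the jet.

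The set $\{P=0\}$ consists of the pairs of planes that meet non-trivially. Where they meet in a line, $\operatorname{adj}(\mathsf{SU})\ne0$, and so $dP\ne0$. The pairs that meet in dimension $l\geq 2$ have codimension $l^2\ge4$. Therefore each system below defines a set of jets whose codimension is at least the number of its equations.
\begin{center}
\begin{tabular}{llll}
&equations&variables&$i$\\\hline
(N1)&$P=P_\theta=P_{\theta\theta}=0$&$\theta,t$&$0$\\
(N1)&$P=P_\theta=P_t=0$&$\theta,t$&$0$\\
(N2)&$P=P_\theta=0$ at $\theta$ and at $\theta'$&$\theta,\theta',t$&$2$\\
(N3)&$P=P_\theta=0$&$\theta$&$0$\\
(N4)&$P=0$ at $\theta$ and at $\theta+n\omega$&$\theta$&$0$
\end{tabular}
\end{center}
In each row there is one more equation than there are variables. In the last row the two points are at least $\kappa(T^*)^{-\nu}\ge h_0$ apart.

Fix the coordinates of $p$ that are not used in Lemma~\ref{submersion}. By Lemma~\ref{directions}, the jets and their derivatives in $p$ are bounded and Lipschitz, with constant $H_0^C$. Here we use that points of $S$ at distance less than $e^{-\ell}$ are joined by an arc in $\hat S$.

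We apply Lemma~\ref{abstract} with $M=\exp((\log H_i)^C)\ge H_0$. By Lemma~\ref{submersion}, its condition on the right inverse holds wherever $|z|_\infty\le1$. So, outside a set of probability $h_0$, the absolute values of the polynomials in a row have sum at least $M^{-C}$ at all such points.

Passing from $P$ to $g$ costs a factor $H_0^C$. If $D$ is large, then $H_0^{-C}M^{-C}\ge h_{i+1}$. Summing over rows, charts and $n$, the probability of failure is at most $CT^*h_0\le e^{-\ell^2/2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{continuation}

We follow the family through the intervals $[t^-,t^+]$ from left to right. The scale $R$ changes from one interval to the next. So we carry along a property that does not refer to it:
\begin{equation}\label{star}
\min_{\theta}\|B^{2T^*}(\theta)\|>e^{-\gamma T^*/4}.
\end{equation}

\begin{lemma}\label{step}
Suppose that $p$ satisfies \textup{(N1)--(N4)}, and that \eqref{star} holds at $t^-$. Then one of the following occurs.
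\begin{itemize}
\item The family is dominated on $[t^-,t^+]$, and \eqref{star} holds at $t^+$.
\item It is dominated on $[t^-,t_c)$ and has a regular collapse at some $t_c\in(t^-,t^+)$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: $|g|\ge h_2$ on $\hat S$ at $t=t^-$.} Suppose that $|g(\theta_0)|<h_2$. Then $\theta_0\in S$, so $I'=[\theta_0-h_1^2,\theta_0+h_1^2]\subset\hat S$. By (N3) and \eqref{outside}, $|g|<h_1/2$ and $|g_\theta|\ge h_1/4$ on $I'$. So at the ends of $I'$ the function $g$ takes values of opposite signs, of size at least $h_1^3/8$.

By Lemma~\ref{removal}(b), the set $S'=\{\theta\in\hat S:|g|<h_1/2\}$ is $(H_1^C,26\eps)$-critical. By (N4), $\theta+n\omega\notin S'$ for $\theta\in I'$ and $0<|n|\le T^*$. So the points of $I'$ have growth $(H_1^C,T^*)$.

By Lemma~\ref{directions}, $g_{T^*}$ is continuous on $I'$ and within $e^{-\gamma T/2}$ of $g$. Hence it vanishes at some $\theta_1$. Then \eqref{product} gives
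\[
\|B^{2T^*}(\theta_1-T^*\omega)\|\le2C_0^2e^{2\eps T^*}e^{-\gamma T^*/2},
\]
which contradicts \eqref{star}.

\emph{Step 2: the angle is not too small.} Suppose that $|g(\cdot,t)|\ge h_4$ on $\hat S$. Lemma~\ref{removal}(b) shows that the empty set is $(H_4^C,26\eps)$-critical. So $A^p_t$ is dominated. It satisfies \eqref{star}, because $\log H_4\le(T^*)^{1/3}$. If this happens for all $t\in[t^-,t^+]$, the first alternative holds.

\emph{Step 3: the first small angle.} Otherwise, let $t_*>t^-$ be the first parameter at which $\min_{\hat S}|g|=h_4$. Let $\theta_*\in S$ be a minimum point, and choose the sign so that $g(\theta_*,t_*)=h_4$. At this point $g_\theta=0$, $g_{\theta\theta}\ge0$ and $g_t\le0$. By (N1),
\[
g_{\theta\theta}\ge h_1/2,\qquad g_t\le-h_1/2 .
\]
By (N3), $t^+-t_*\ge h_2$.

Let $I=[\theta_*-h_2,\theta_*+h_2]$, and keep $t=t_*$. Then $g_{\theta\theta}\ge h_1/4$ on $I$. At the ends of $I$ we have $g\ge h_1h_2^2/8\ge h_3$.

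Consider the minimum of $|g|$ over the closure of $\hat S\setminus I$. Since $g$ has no zeros, this minimum is attained at an end of $I$, on $\partial\hat S$, or at a critical point of $g$. By the previous bound, \eqref{outside} and (N2), respectively, it is at least $h_3/2$.

Let $\cN$ be the ball of radius $h_3^2$ around $A^p_{t_*}$. On $\cN$, the functions $g_T$ and $\partial_\theta^2g_T$ change by at most $H_0^Ch_3^2$. So Theorem~\ref{aposteriori} applies to $\hat S$, $I$ and $\cN$, with $Q=4H_3$.

The function $\varphi(t)=\Phi(A^p_t)$ satisfies $h_4/2\le\varphi(t_*)\le2h_4$. The derivative of $\min_Ig$ is the value of $g_t$ at a point of $I$. So $\varphi'\le-h_1/4$ on $[t_*,t_*+h_3^3]$. Hence $\varphi$ has a first zero $t_c\in(t_*,t_*+8h_4/h_1]$, and this zero is transversal.

The family is dominated on $[t^-,t_*]$ by Step 2, and on $[t_*,t_c)$ because $\varphi>0$ there. This is the second alternative.
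\end{proof}

We now finish the proof. By Lemma~\ref{conditions}, the probability that (N1)--(N4) fail for some relevant pair is at most $\lceil e^{2\ell}\rceil e^{-\ell^2/2}$. By the Borel--Cantelli lemma, almost every $p$ satisfies these conditions for all large $\ell$.

Take such a $p$. Suppose that $A^p_t\in\cU'$ on $[t_0,t_1]$ and that $A^p_{t_0}$ is dominated. By Remark~\ref{true}, \eqref{star} holds at $t_0$ for large $\ell$. Applying Lemma~\ref{step} repeatedly, we obtain the following alternative.
\begin{itemize}
\item[(A)] Either the family is dominated on $[t_0,t_1]$, or its first non-dominated parameter after $t_0$ lies in $(t_0,t_1)$ and is a regular collapse.
\end{itemize}

Cover $\cG$ by countably many balls $\cU'$, and let $t_0<t_1$ range over the rationals in $[0,1]$. Any collapse is the first one in some interval $[t_0,t_1]$ on which the family stays in one of the balls and starts out dominated. So, for almost every $p$, all collapses of $A^p_t$ are regular and occur at irrational parameters.

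For rational $t_0<t_1$, let $\cO(t_0,t_1)$ be the open set of families that lie in $\cG$ on $[t_0,t_1]$ and are dominated at $t_0$. Let $\cO'(t_0,t_1)$ be the subset on which (A) holds. This subset is open, since domination on a compact interval and the transversal crossing of a fold surface are both stable.

The family $A_t$ in \eqref{probe} was arbitrary. So we have shown that the Borel set $\cO(t_0,t_1)\setminus\cO'(t_0,t_1)$ is shy. It is relatively closed and has empty interior, so it is nowhere dense. The case $[t_0,t_1]=[0,1]$ gives (b). The union of these sets over all rational intervals gives (a). \qed

\subsection{Proof of Theorem~\ref{schrodinger}}\label{schr}

We take $t=\pm E$, in intervals with rational endpoints. In place of \eqref{probe}, we add $\sum e^{-j^2}p_je_j$ to $v$, with scalar $p_j$. Only Lemma~\ref{submersion} and the second row of the table in Lemma~\ref{conditions} need to be changed.

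Let $\psi^s$ and $\psi^u$ be solutions of $H_\theta\psi=E\psi$ such that $(\psi_0,\psi_{-1})$ is a unit vector in $\tilde E^s_N$ and $\tilde E^u_N$, respectively. Vary the potential at the sites by $\dot v_n$. The Wronskian $w_n=\psi_n\dot\psi_{n-1}-\dot\psi_n\psi_{n-1}$ satisfies $w_{n+1}-w_n=\dot v_n\psi_n^2$. So the two lines turn with angular velocities
\[
-\sum_{0\le n<N}\dot v_n(\psi^s_n)^2\qquad\text{and}\qquad\sum_{-N\le n<0}\dot v_n(\psi^u_n)^2 .
\]
Both $(\psi_0^s)^2+(\psi_1^s)^2$ and $(\psi^u_{-1})^2+(\psi^u_{-2})^2$ are at least $1/C$. Hence one of the sites $n=0,1$ controls $\tilde z^s$, and one of the sites $n=-1,-2$ controls $\tilde z^u$. With these sites, the proof of Lemma~\ref{submersion} applies to the jets $(z,z_\theta,z_{\theta\theta})$. This suffices for all rows of the table except the second.

That row is not needed. Changing $E$ amounts to a constant $\dot v_n$, so the two lines turn in opposite directions, with speeds at least $1/C$. Up to sign, $g$ is the sine of the angle between $E^u_T$ and $E^s_T$. By Lemma~\ref{directions}, $|g_t|\ge1/C$ wherever $|g|\le1/2$. So (N1) holds, and Section~\ref{continuation} applies without change.

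Finally, let $\xi$ be a unit vector in the common line represented by $s_c$ and $u_c$. Since $\det A_c=1$, the norm in \eqref{alphan} equals $|A_c^n(\theta_c)\xi|^2$. As $\alpha_n$ grows exponentially, $\xi$ generates an exponentially decaying eigenfunction. \qed

\appendix

\section{An Abstract Quantitative Transversality Lemma}\label{appendix}

We use two facts about the common zero set $Z\subset\R^d$ of real polynomials $P_1,\dots,P_l$. In this appendix, $C$ depends only on these polynomials.
\begin{itemize}
\item The H\"ormander--\L ojasiewicz inequality \cite{Hor58} states that
\[
\sum_i|P_i(\zeta)|\ge C^{-1}(1+|\zeta|)^{-C}\min\{1,\operatorname{dist}(\zeta,Z)\}^C .
\]
\item If $Z$ has codimension at least $l$ and $\delta\le1$, then the $\delta$-neighborhood of $Z$ meets any unit ball in a set of volume at most $C\delta^l$ \cite{Won93}.
\end{itemize}

\begin{lemma}\label{abstract}
Suppose that $Z$ has codimension at least $l$. Let $M\ge2$ and $X\subset[0,1]^{l-1}$. Let $\mathcal P\subset\R^n$ be a box with $n\le M$ and side lengths in $[1/M,2]$, endowed with the supremum norm. Let $F:X\times\mathcal P\to\R^d$ be such that $F$ and $D_pF$ are bounded by $M$ and are $M$-Lipschitz.

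Then, for all $p$ outside a set of relative measure $1/M$, we have
\[
\sum_i|P_i(F(x,p))|\ge M^{-C}
\]
at every $x\in X$ at which $D_pF(x,p)$ has a right inverse of norm at most $M$.
\end{lemma}

\begin{proof}
Let $\delta=M^{-C'}$, with $C'$ large. By the first fact, it suffices to bound the measure of the set of $p$ for which $\operatorname{dist}(F(x,p),Z)<\delta$ at some such $x$.

Take a maximal $\delta$-separated subset of $X$. It has at most $C\delta^{1-l}$ points. At the point $x_0$ of this subset nearest to $x$, we have $\operatorname{dist}(F(x_0,p),Z)<2M\delta$. Moreover, $D_pF(x_0,p)$ has a right inverse of norm at most $2M$.

Fix $x_0$, and cut $\mathcal P$ into boxes with sides in $[\eta/2,\eta]$, where $\eta=M^{-C''}$. Consider a box that contains a point with such a right inverse. By the Cauchy--Binet formula, some $d\times d$ minor of $D_pF$ at that point has absolute value at least $M^{-C}$. The corresponding submatrix has an inverse of norm at most $M^C$.

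Choose $C''$ large, independently of $C'$. Then, whatever the values of the other $n-d$ coordinates in the box, $F(x_0,\cdot)$ is an injective function of these $d$ coordinates. Its Jacobian is at least $M^{-C}$ in absolute value, and its image lies in a unit ball. By the second fact and Fubini's theorem, the set where $\operatorname{dist}(F,Z)<2M\delta$ has relative measure at most $M^C\eta^{-d}\delta^l$ in the box.

Averaging over the boxes and summing over $x_0$ gives the bound $M^C\delta$, with $C$ independent of $C'$. This is at most $1/M$ when $C'$ is large.
\end{proof}

\end{document}
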